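\documentclass[a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Que}[Thm]{Question}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Fact}[Thm]{Fact}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dy}{\mathrm{dy}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\supp}{supp}

\title[Sharp dimension dependence of discrete maximal functions]{Sharp dimension dependence of discrete maximal functions over convex bodies}
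\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast the discrete Hardy--Littlewood maximal operator over a symmetric convex body in $\R^d$ can grow with the dimension. For each $1<p<\infty$ its largest possible norm on $\ell^p(\Z^d)$ has order $(d\log d)^{1/p}$, and its largest weak type $(1,1)$ constant has order $d\log d$. Thus the Stein--Str\"omberg inequality holds on the integer lattice for every norm, and there it is optimal, logarithm included. The earlier bounds were logarithmic from below and exponential from above. The extremal bodies are almost ellipsoids. For dyadic radii we show that the exponent of growth is $1/(2p)$. We also prove that each of the two symmetries defining 1-symmetric bodies, taken alone, allows growth $d^{1/p}$. For permutation invariance this answers a question of Niksi\'nski.
\end{abstract}

\maketitle
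\tableofcontents

\section{Introduction}

\subsection{Statements of the results}

\begin{Defn}
Let $\K_d$ be the family of \textit{symmetric convex bodies} in $\R^d$, that is, of compact convex sets $G=-G$ with non-empty interior. A body $G\in\K_d$ is
\begin{itemize}
\item \textit{permutation invariant} if every permutation of the coordinates preserves it;
\item \textit{1-unconditional} if every change of signs of the coordinates preserves it;
\item \textit{1-symmetric} if it has both of these properties;
\item in \textit{isotropic position} if the covariance matrix of the uniform distribution on $G$ is a multiple of the identity.
\end{itemize}
\end{Defn}

Given $G\in\K_d$ and $f:\Z^d\to\C$, put
\[
\M_t^Gf(x)=\frac1{|tG\cap\Z^d|}\sum_{y\in tG\cap\Z^d}f(x-y),
\qquad
\M_*^Gf=\sup_{t>0}|\M_t^Gf|.
\]
We study the strong and weak type constants
\[
C_p(G)=\|\M_*^G\|_{\ell^p(\Z^d)\to\ell^p(\Z^d)},
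\qquad
W_p(G)=\|\M_*^G\|_{\ell^p(\Z^d)\to\ell^{p,\infty}(\Z^d)}.
\]
They satisfy $1\le W_p(G)\le C_p(G)$. For Euclidean balls and cubes, $C_p(G)$ is bounded independently of $d$ when $p>1$ \cite{HNW,MSW}. For general bodies this is false: Bourgain, Mirek, Stein and Wr\'obel \cite{cubes} found ellipsoids with $C_p(G)\gtrsim_p(\log d)^{1/p}$. On the other side, the classical covering argument gives an upper bound that is exponential in $d$. Our main result identifies the true order for every $p$.

\begin{Thm}\label{main}
For all $d\ge2$ and $p\in[1,\infty)$ we have
\[
\sup_{G\in\K_d}W_p(G)\approx(d\log d)^{1/p},
\]
with absolute implied constants. For $p\in(1,\infty)$ we also have
\[
\sup_{G\in\K_d}C_p(G)\approx_p(d\log d)^{1/p}.
\]
In each dimension a single body $G$ gives all the lower bounds, and it satisfies
$G\subseteq\mathcal E\subseteq\big(1+300\frac{\log d}{d}\big)G$ for some ellipsoid $\mathcal E$.
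\end{Thm}

The upper bound for $p=1$ is the discrete counterpart of the theorem of Stein and Str\"omberg \cite{StStr}. It implies their theorem, because the continuous constants never exceed the discrete ones \cite{KMPW}. The lower bound shows that on $\Z^d$ nothing is gained by passing to larger $p$, beyond what interpolation gives. This is very different from the situation on $\R^d$, where the bounds are dimension-free for every body when $p>3/2$ \cite{B2,Car}. By a linear change of variables, Theorem \ref{main} applies to any lattice of rank $d$ equipped with any norm.

Let $C_p^{\dy}(G)$ and $W_p^{\dy}(G)$ be the analogous constants for $\sup_{n\in\Z}|\M_{2^n}^Gf|$. Niksi\'nski \cite{Ni} proved that for $p\ge2$ they are bounded uniformly over 1-symmetric bodies. For general bodies, restricting to dyadic radii halves the exponent of growth.

\begin{Thm}\label{dyadic}
For all $d\ge2$ and $p\in[1,\infty)$ we have
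\[
d^{1/(2p)}\lesssim\sup_{G\in\K_d}W_p^{\dy}(G)\lesssim(d\log d)^{1/(2p)}.
\]
For $p>1$ the same holds for $C_p^{\dy}(G)$, with the upper constant depending on $p$. The lower bound is given by a parallelepiped.
\end{Thm}

Polynomial growth persists in classes of bodies that are close to those for which dimension-free estimates are known.

\begin{Thm}\label{classes}
Let $d\ge96$. The following statements hold for all $p\in[1,\infty)$, with bodies that do not depend on $p$.
\begin{enumerate}
\item The permutation invariant body
\[
G=\Big\{x\in\R^d:\ \Big|x_i-\frac{x_1+\dots+x_d}{2d}\Big|\le1\text{ for all }i\Big\}
\]
satisfies $W_p(G)\ge\frac15\lfloor d/3\rfloor^{1/p}$.
\item Arbitrarily close to $[-1,1]^d$ there are 1-unconditional bodies $G$ in isotropic position with $W_p(G)\ge\frac12(d/96)^{1/p}$.
\item There is an ellipsoid $G\in\K_d$ with $W_p(G)\gtrsim d^{1/(3p)}$.
\end{enumerate}
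\end{Thm}

The body in (1) is the cube stretched by a factor of two along its main diagonal. It gives an affirmative answer to \cite[Question 1.9]{Ni}, which asks whether $C_2(G)$ is unbounded over permutation invariant bodies. By Theorem \ref{main}, the bounds in (1) and (2) are optimal up to a factor of order $(\log d)^{1/p}$.

The upper bounds rest on the following theorem about lattice points. When $t$ is multiplied by $2^{1/d}$, the volume of $tG$ doubles, while $|tG\cap\Z^d|$ may jump by a factor exponential in $d$. We show that the total size of the large jumps is controlled by the dimension alone.

\begin{Thm}\label{growth}
Let $d\ge2$ and $G\in\K_d$. For $n\in\Z$ put
\begin{equation}\label{eq:an}
t_n=2^{n/d},\qquad a_n=\log\frac{|t_{n+1}G\cap\Z^d|}{|t_nG\cap\Z^d|},
\end{equation}
where $\log$ is the logarithm to base $2$. Then
\[
\sum_{n\in\Z}(a_n-3)_+\le18\,d\log d.
\]
\end{Thm}

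The lower bound in Theorem \ref{main} has a different source. In a lattice with no short vectors, the primitive vectors of length at most $d^{1/5}$ point in well separated directions. A small perturbation of the Euclidean norm can therefore change at will the order in which the vectors of a thin shell enter a growing ball. We choose this order so that, about $d\log d$ times, the ball doubles by acquiring points from just one new pair of opposite cosets of a fixed sublattice.

\subsection{Known results}

\subsubsection{Maximal functions on $\R^d$ and on metric spaces}
Stein and Str\"omberg \cite{StStr} proved that the maximal operator on $\R^d$ associated with any symmetric convex body has weak type $(1,1)$ constant $O(d\log d)$. For Euclidean balls they obtained $O(d)$, which Spector and Stockdale \cite{SS} improved to $O(\sqrt d\log d)$. For cubes, Aldaz \cite{Al} showed that the constant tends to infinity, and Iakovlev and Str\"omberg \cite{IS} gave the lower bound $cd^{1/4}$. Dimension-free $L^p$ bounds for all symmetric convex bodies were proved by Bourgain \cite{B1} for $p=2$, and by Bourgain \cite{B2} and Carbery \cite{Car} for $p>3/2$.

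Naor and Tao \cite{NT} extended the $O(d\log d)$ bound to metric measure spaces with a strong microdoubling property. In the translation invariant case, this property says that enlarging a ball by the factor $1+1/d$ multiplies its measure by at most a constant. They also constructed an invariant metric on an abelian group for which this weak type $(1,1)$ bound is attained. Their theorem does not cover norms on $\Z^d$, where microdoubling already fails for the cube, and their example is not a normed lattice.

\subsubsection{Discrete maximal functions}
The following results are the closest to ours.
\begin{itemize}
\item The ellipsoids with $C_p(G)\gtrsim_p(\log d)^{1/p}$ appear in \cite[Theorem 2]{cubes}. We know of no faster growth on $\ell^p(\Z^d)$, $p>1$, in the literature.
\item By \cite[Theorem 1]{cubes}, the discrete operator is controlled by the continuous one on the radii for which $tG\supseteq[-d/2,d/2]^d$. For an elongated body, the number of lattice points can double arbitrarily many times below this threshold. We know of no earlier subexponential bound valid for all bodies and all radii.
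\item Dimension-free bounds for cubes were obtained in \cite{cubes} for $p>3/2$, and by Mirek, Szarek and Wr\'obel \cite{MSW} for all $p>1$.
\item For Euclidean balls, dyadic radii and $p\ge2$ were treated in \cite{balls}. Hormozi, Niksi\'nski and Wr\'obel \cite{HNW} obtained all radii and all $p>1$, answering a question of Stein; see also Jin and Su \cite{JS}.
\item For 1-symmetric bodies and $p\ge2$, Niksi\'nski \cite{Ni} proved dimension-free bounds for dyadic radii and for small radii, and conjectured them for all radii. He showed that both of his theorems fail for 1-unconditional bodies in isotropic position. In that construction, a norm of order $K^{1/p}$ requires a dimension that is a tower of exponentials of height about $K$.
\end{itemize}

\subsubsection{Sources of the methods}
We use the maximal inequality of Lindenstrauss \cite{Li}. The idea of deriving a Stein--Str\"omberg bound from it, by splitting the radii into sparse classes, comes from \cite{NT}. Counting lattice points through successive minima and volumes of sections is classical; see \cite{Gr}, and \cite{FH} for a recent use together with Brunn's theorem. Our test functions generalize the parity functions of \cite{cubes}, which are also used in \cite{Ni}. The lattice in Section \ref{sec:construction} comes from an argument of Rogers \cite{Ro1}. The new ingredients are Theorem \ref{growth}, Lemma \ref{sumset} and the constructions of the bodies.

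\subsection{Questions and conjectures}
Theorems \ref{dyadic} and \ref{classes} do not give exact orders. In the dyadic case we expect the lower bound to be the correct one.

\begin{Conj}
For all $d\ge2$ we have $\sup_{G\in\K_d}W_1^{\dy}(G)\lesssim\sqrt d$.
\end{Conj}

The widest remaining gap concerns Euclidean balls on arbitrary lattices.

\begin{Que}
What is the order of the supremum of $C_2(G)$ over ellipsoids $G\in\K_d$? Our results place it between $d^{1/6}$ and $(d\log d)^{1/2}$.
\end{Que}

\subsection{Notation}
We write $[n]=\{1,\dots,n\}$ and $a_+=\max(a,0)$. All logarithms are to base $2$. The symbol $|A|$ denotes the cardinality of a finite set $A$. For a vector $x$, $|x|$ is its Euclidean length and $\supp(x)$ is the set of indices of its non-zero coordinates. The norm with unit ball $G$ is $\|\cdot\|_G$. When $G$ is fixed, we put
\[
B_t=tG\cap\Z^d,\qquad N(t)=|B_t|.
\]
A non-zero vector of a lattice is \textit{primitive} if it is not of the form $au$ with $u$ in the lattice and $a\ge2$ an integer. We use $\|g\|_{\ell^{p,\infty}}=\sup_{\lambda>0}\lambda|\{|g|>\lambda\}|^{1/p}$. The relation $X\lesssim Y$ means $X\le CY$ with an absolute constant $C$, and $X\approx Y$ means $X\lesssim Y\lesssim X$. A subscript lists the parameters on which the constants may depend. The radii in \eqref{eq:an} satisfy
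\begin{equation}\label{eq:grid}
t_{n-1}\le\Big(1-\frac1{2d}\Big)t_n,\qquad\Big(1+\frac1{2d}\Big)t_n\le t_{n+1}.
\end{equation}

\section{Basic definitions and facts}

We begin by reducing all upper bounds to the case $p=1$.

\begin{Lem}\label{interp}
For $G\in\K_d$ and $p\in(1,\infty)$ we have
\[
W_p(G)\le2W_1(G)^{1/p},\qquad C_p(G)\le2\Big(\frac p{p-1}W_1(G)\Big)^{1/p}.
\]
The same inequalities hold for the dyadic constants.
\end{Lem}

\begin{proof}
The part of $f$ on which $|f|\le\lambda/2$ contributes at most $\lambda/2$ to any average. Hence
\[
|\{\M_*^Gf>\lambda\}|\le\frac{2W_1(G)}\lambda\sum_{|f(x)|>\lambda/2}|f(x)|.
\]
The right-hand side is at most $2^pW_1(G)\lambda^{-p}\|f\|_{\ell^p}^p$, which gives the first bound. Integrating the displayed inequality against $p\lambda^{p-1}d\lambda$ gives the second. The dyadic case is identical.
\end{proof}

The next lemma is a special case of the maximal inequality of Lindenstrauss \cite{Li}. We include his random selection argument, which is short in this setting.

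\begin{Lem}\label{tempered}
Let $\{0\}=F_0\subseteq F_1\subseteq\dots\subseteq F_m$ be finite symmetric subsets of $\Z^d$ such that $|F_j+F_{j-1}|\le A|F_j|$ for $j\in[m]$. Let $\mathcal A_jf(x)$ be the average of $f$ over $x+F_j$. Then for $0\le f\in\ell^1(\Z^d)$ and $\lambda>0$ we have
\[
\lambda\Big|\Big\{\max_{j\in[m]}\mathcal A_jf>\lambda\Big\}\Big|\le2(1+A)\|f\|_{\ell^1}.
\]
\end{Lem}

\begin{proof}
The sets $E_j=\{\mathcal A_jf>\lambda\}$ are finite. For $j=m,m-1,\dots,1$ in turn, let
\[
D_j=E_j\setminus\bigcup_{i>j}(\Sigma_i+F_i+F_{i-1}),
\]
and form $\Sigma_j$ by retaining each point of $D_j$ independently with probability $1/|F_j|$. The sets $\Omega_j=\Sigma_j+F_j$ are pairwise disjoint, since $-F_j\subseteq F_{i-1}$ for $j<i$.

Condition on $D_j$. For $y\in\Z^d$ put $s(y)=|D_j\cap(y+F_j)|/|F_j|\in[0,1]$. The probability that $y\in\Omega_j$ is at least $1-e^{-s(y)}\ge s(y)/2$. Moreover
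\[
\sum_ys(y)f(y)=\sum_{x\in D_j}\mathcal A_jf(x)\ge\lambda|D_j|.
\]
It follows that
\[
\|f\|_{\ell^1}\ge\E\sum_j\sum_{y\in\Omega_j}f(y)\ge\frac\lambda2\sum_j\E|D_j|.
\]
Finally, $\bigcup_jE_j$ is covered by the sets $D_j$ and $\Sigma_j+F_j+F_{j-1}$, and
\[
\E|\Sigma_j+F_j+F_{j-1}|\le A|F_j|\,\E|\Sigma_j|=A\,\E|D_j|.\qedhere
\]
\end{proof}

By monotone convergence, the same bound holds for a countable nested family whose finite subfamilies all satisfy the hypothesis.

All our lower bounds come from concentration of lattice points on cosets.

\begin{Defn}
Let $K\in\N$ and $\delta>0$. A body $G\in\K_d$ is \textit{$(K,\delta)$-biased} at the radii $\tau_1,\dots,\tau_K$ if there are a finite abelian group $\Gamma$, a homomorphism $\chi:\Z^d\to\Gamma$ and distinct elements $g_1,\dots,g_K\in\Gamma$ such that
\[
|\{y\in B_{\tau_j}:\chi(y)=g_j\}|\ge\delta N(\tau_j)\qquad\text{for all }j\in[K].
\]
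\end{Defn}

\begin{Lem}\label{test}
If $G$ is $(K,\delta)$-biased at some radii, then $W_p(G)\ge\delta K^{1/p}$ for all $p\in[1,\infty)$. If these radii are powers of $2$, then also $W_p^{\dy}(G)\ge\delta K^{1/p}$.
\end{Lem}

\begin{proof}
Let $Q_R=[-R,R]^d\cap\Z^d$, and fix $R_0$ such that $Q_{R_0}$ contains all the sets $B_{\tau_j}$. Let $f$ be the indicator function of $Q_{R+R_0}\cap\ker\chi$. If $x\in Q_R$ and $\chi(x)=g_j$, then $f(x-y)=1$ for every $y\in B_{\tau_j}$ with $\chi(y)=g_j$. So $\M^G_{\tau_j}f(x)\ge\delta$, and
\[
\frac{\big\|\max_j\M^G_{\tau_j}f\big\|_{\ell^{p,\infty}}^p}{\|f\|_{\ell^p}^p}
\ge\delta^p\sum_{j=1}^K\frac{|Q_R\cap\chi^{-1}(g_j)|}{|Q_{R+R_0}\cap\ker\chi|}.
\]
Each set $\chi^{-1}(g_j)$ is non-empty, so it is a translate of the finite index sublattice $\ker\chi$. Hence every summand tends to $1$ as $R\to\infty$.
\end{proof}

We shall use three classical results without proof. The first two can be found in \cite{Gr}. The third is needed only for Theorem \ref{classes}(3).

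\begin{Fact}[Brunn's theorem]\label{brunn}
Let $G\in\K_d$, let $E\subseteq\R^d$ be a linear subspace of dimension $k\ge1$, and let $z\in\R^d$. Then $s\mapsto\Vol_k(G\cap(sz+E))$ is non-increasing on $[0,\infty)$.
\end{Fact}

\begin{Fact}[Minkowski's second theorem]\label{mink}
For $G\in\K_d$ and $i\in[d]$, let $\lambda_i$ be the least $t$ for which $B_t$ contains $i$ linearly independent vectors. Then $\lambda_1\cdots\lambda_d\Vol_d(G)\le2^d$.
\end{Fact}

\begin{Fact}[Siegel \cite{Si}, Rogers \cite{Ro2}]\label{rogers}
Let $n\ge3$, and choose a lattice of covolume $D$ in $\R^n$ according to the $\mathrm{SL}_n(\R)$-invariant probability measure. The number of its primitive vectors of length at most $r$ has mean $V=\Vol_n(\{|x|\le r\})/(\zeta(n)D)$ and variance $2V$.
\end{Fact}

\section{Lattice points in dilates of a convex body}

Fix $d\ge2$ and $G\in\K_d$. To prove Theorem \ref{growth}, we replace counting by integration in the directions in which the lattice is already very fine. Let $\lambda_1\le\dots\le\lambda_d$ be as in Fact \ref{mink}, and choose linearly independent $v_1,\dots,v_d\in\Z^d$ with $\|v_i\|_G=\lambda_i$. Put $V_0(t)=N(t)$, and for $k\in[d]$ put
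\[
V_k(t)=\int_{[-1/2,1/2]^k}\Big|\Big\{x\in\Z^d:\ x+\sum_{i=1}^ku_iv_i\in tG\Big\}\Big|\,du.
\]

\begin{Lem}\label{monotone}
For $0\le k\le d$ the function $t\mapsto t^{-k}V_k(t)$ is non-decreasing. Moreover $V_d(t)=t^d\Vol_d(G)$.
\end{Lem}

\begin{proof}
The case $k=0$ is clear. For $k\ge1$, let $R_k$ be a set of representatives of $\Z^d/(\Z v_1+\dots+\Z v_k)$, and let
\[
\phi_k(z)=\Vol_k\Big(\Big\{u\in\R^k:\ z+\sum_{i=1}^ku_iv_i\in G\Big\}\Big).
\]
Summing over each coset unfolds the integral to $\R^k$, and gives
\[
V_k(t)=t^k\sum_{x\in R_k}\phi_k(x/t).
\]
By Fact \ref{brunn}, each term $\phi_k(x/t)$ is non-decreasing in $t$. For $k=d$ we have $|R_d|=|\det(v_1,\dots,v_d)|$, and $\phi_d$ is the constant $\Vol_d(G)/|R_d|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
For $n\in\Z$ define
\[
k(n)=|\{i\in[d]:d^2\lambda_i\le t_n\}|,\qquad U_n=V_{k(n)}(t_n),\qquad
\Pi_n=\prod_{i=1}^d\max\Big(1,\frac{t_n}{d^2\lambda_i}\Big).
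\]
If all $|u_i|\le1/2$, then $\|\sum_{i\le k(n)}u_iv_i\|_G\le t_n/(2d)$. Hence \eqref{eq:grid} gives
\begin{equation}\label{eq:sandwich}
N(t_{n-1})\le U_n\le N(t_{n+1}).
\end{equation}
Let $\Phi_n=\log(U_n/\Pi_n)$. For all sufficiently negative $n$ we have $\Phi_n=0$. For all sufficiently large $n$, Lemma \ref{monotone} and Fact \ref{mink} give
\[
\Phi_n=\Phi_\infty:=\log\big(d^{2d}\lambda_1\cdots\lambda_d\Vol_d(G)\big)\le2d\log d+d.
\]
So only finitely many of the differences $\Delta_n=\Phi_{n+2}-\Phi_{n-1}$ are non-zero, and their sum is $3\Phi_\infty$.

By \eqref{eq:sandwich} we have $U_{n+2}/U_{n-1}\ge N(t_{n+1})/N(t_n)$. Also $\Pi_{n+2}/\Pi_{n-1}\le(2^{3/d})^d=8$. Therefore
\begin{equation}\label{eq:delta}
\Delta_n\ge a_n-3\ge-3\qquad\text{for all }n.
\end{equation}
If $k(n-1)=k(n+2)=k$, then $\Pi_{n+2}/\Pi_{n-1}=(t_{n+2}/t_{n-1})^k$, and Lemma \ref{monotone} shows that $\Delta_n\ge0$. The function $k(\cdot)$ is non-decreasing and has at most $d$ jumps, so this applies to all but at most $3d$ values of $n$. By \eqref{eq:delta}, the negative terms $\Delta_n$ thus add up to at least $-9d$. We conclude that
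\[
\sum_n(a_n-3)_+\le\sum_n(\Delta_n)_+\le3\Phi_\infty+9d\le6d\log d+12d\le18d\log d.\qedhere
\]
\end{proof}

\begin{Rem}
The order $d\log d$ in Theorem \ref{growth} is attained by $G=[-1,1]^d$. At each integer $j\ge1$ the function $\log N(t)$ jumps by $d\log\frac{2j+1}{2j-1}\ge d/j$, and it suffices to sum over $j\le d/6$.
\end{Rem}

For dyadic radii we need one more estimate. It shows that even if $N$ jumps by a factor $2^h$ just after $t$, adding $B_s$ to $B_t$ has little effect once $t/s$ exceeds $2^h$ times a power of $d$.

\begin{Lem}\label{sumset}
For all $s,t>0$ and $m\in\N$ we have
\[
|B_t+B_s|\le N(t)+\frac dm\,N\big(t+(d+m)s\big).
\]
\end{Lem}

\begin{proof}
Write $\#H=|H\cap\Z^d|$. If $H$ is compact and convex and $0\ne w\in\Z^d$, then
\begin{equation}\label{eq:linear}
\#(H+[-m,m]w)-\#H=m\big(\#(H+[-1,1]w)-\#H\big).
\end{equation}
Indeed, on a line parallel to $w$ that meets $H$, the set $(H+[-1,1]w)\setminus H$ consists of two half-open segments. On the same line, $(H+[-m,m]w)\setminus H$ is the disjoint union of $m$ translates of each of them by integer multiples of $w$.

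We may assume that $B_s\ne\{0\}$. Among the bases of the linear span of $B_s$ that consist of elements of $B_s$, choose one, $w_1,\dots,w_k$, that spans a parallelepiped of maximal volume. By Cramer's rule, $B_s\subseteq\sum_i[-1,1]w_i$. Put $H_0=tG$ and $H_i=H_{i-1}+[-1,1]w_i$, so that $|B_t+B_s|\le\#H_k$. Since $H_{i-1}+[-m,m]w_i\subseteq(t+(d+m)s)G$, identity \eqref{eq:linear} gives
\[
\#H_i-\#H_{i-1}\le\frac1mN\big(t+(d+m)s\big).
\]
Summing over $i\le k\le d$ completes the proof.
\end{proof}

\section{Lattice points in almost Euclidean bodies}\label{sec:construction}

This section constructs the extremal bodies of Theorem \ref{main}.

\begin{Prop}\label{extremal}
For all sufficiently large $d$ there are $G\in\K_d$ and $K\ge\frac1{20}d\log d$ such that $G$ is $(K,1/4)$-biased. Moreover $G\subseteq\mathcal E\subseteq(1+300\frac{\log d}d)G$ for some ellipsoid $\mathcal E$.
\end{Prop}

It is convenient to keep the Euclidean ball fixed and to change the lattice. The following lemma is essentially due to Rogers \cite{Ro1}.

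\begin{Lem}\label{lattice}
There are a lattice $\Lambda\subseteq\R^d$ of rank $d$ and a number $\rho\ge2^{-d}$ such that all non-zero vectors of $\Lambda$ have length at least $1$, and $n(r)=|\{v\in\Lambda:|v|\le r\}|$ satisfies
\begin{equation}\label{eq:count}
\rho(r-2)_+^d\le n(r)\le\rho(r+2)^d\qquad\text{for all }r\ge0.
\end{equation}
\end{Lem}

\begin{proof}
Consider the lattices that contain $\Z^d$ and have no non-zero vector shorter than $1$. Each of them gives a packing of balls of radius $1/2$, so the index of $\Z^d$ in them is bounded. Let $\Lambda$ be one with the largest index. Every $z\in\frac12\Lambda$ is at distance less than $1$ from $\Lambda$, since otherwise $\Lambda\cup(z+\Lambda)$ would be a larger such lattice. Hence the covering radius $\mu=\max_{x\in\R^d}\operatorname{dist}(x,\Lambda)$ satisfies $\mu\le\mu/2+1$, that is, $\mu\le2$.

It follows that the Voronoi cells of the points counted by $n(r)$ lie in the ball of radius $r+2$ and, if $r>2$, cover the ball of radius $r-2$. This gives \eqref{eq:count}, with $\rho$ equal to the volume of the unit ball divided by the covolume of $\Lambda$. Taking $r=0$ shows that $\rho\ge2^{-d}$.
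\end{proof}

The next lemma allows us to prescribe a norm on each short primitive vector independently.

\begin{Lem}\label{prescribe}
Let $\Lambda$ be as above, let $T\ge1$ and let $0<\varepsilon\le1/(4T^4)$. Denote by $P$ the set of primitive vectors of $\Lambda$ of length at most $T$. Suppose that $w:P\to\R$ is even and that $|v|\le w(v)\le(1+\varepsilon)|v|$ for $v\in P$. Then there is a norm on $\R^d$ such that
\[
|x|\le\|x\|\le(1+\varepsilon)|x|\quad\text{for }x\in\R^d,\qquad\|v\|=w(v)\quad\text{for }v\in P.
\]
\end{Lem}

\begin{proof}
Define
\[
\|x\|=\max\Big(|x|,\ \max_{u\in P}\frac{w(u)\,|x\cdot u|}{|u|^2}\Big).
\]
This is a norm, and it has the first property. Fix $v\in P$. For $x=v$, the terms with $u=\pm v$ equal $w(v)$.

Any other $u\in P$ is linearly independent of $v$, since both vectors are primitive. In the plane that they span, the open discs of radius $1/2$ centered at the points of $\Z u+\Z v$ are disjoint. So the angle $\theta$ between $u$ and $v$ satisfies $|u||v|\sin\theta\ge\pi/4$, and
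\[
|\cos\theta|\le1-\frac{\sin^2\theta}2\le1-\frac{\pi^2}{32T^4}\le1-\varepsilon.
\]
The term corresponding to $u$ is therefore at most $(1+\varepsilon)(1-\varepsilon)|v|\le w(v)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{extremal}]
Throughout the proof $d$ is sufficiently large. Take $\Lambda$ from Lemma \ref{lattice} and a prime $q\in[d^2,2d^2]$. Put
\[
T=d^{1/5},\qquad\eta=\frac{100\log d}d,\qquad r_k=d^{1/10}(1+\eta)^k,\qquad n_k=n(r_k).
\]
Let $m$ be the largest integer with $r_m\le T$. Since $\log(1+\eta)\ge\eta$, we have $m\le d/1000$.

\medskip
\textbf{1) The shells.}
For $0\le k<m$, let $P_k$ be the set of primitive vectors with $r_k<|v|\le r_{k+1}$, and let
\[
l_k=\Big(\Big\lfloor\log\frac{n_{k+1}}{4qn_k}\Big\rfloor\Big)_+,\qquad K=\sum_{k=0}^{m-1}l_k.
\]
We have $\log(n_{k+1}/n_k)-3\log d\le l_k\le\log(n_{k+1}/n_k)$. By \eqref{eq:count} we also have $\log(n_m/n_0)=(\frac1{10}+o(1))d\log d$. Summing over $k$ gives
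\begin{equation}\label{eq:K}
\frac1{20}d\log d\le K\le d\log d<\frac q2.
\end{equation}

A non-zero vector of length at most $r_{k+1}$ that is not primitive has the form $au$, where $2\le a\le T$ is an integer, $u\in\Lambda$ and $|u|\le r_{k+1}/2$. Since $r_{k+1}/2+2\le\frac23(r_k-2)$, the number of such vectors is at most
\begin{equation}\label{eq:nonprim}
T\rho\Big(\frac{r_{k+1}}2+2\Big)^d\le T\Big(\frac23\Big)^dn_k\le n_k.
\end{equation}
Call $k$ \textit{active} if $l_k\ge1$. For active $k$ we have $n_{k+1}\ge4q2^{l_k}n_k$, and so
\begin{equation}\label{eq:Pk}
|P_k|\ge n_{k+1}-2n_k\ge2q\,2^{l_k}n_k.
\end{equation}
In particular $|P_k|\ge n_0\ge2^{-d}(r_0-2)^d\ge2^d$.

\medskip
\textbf{2) The homomorphism.}
Choose a homomorphism $\chi:\Lambda\to\Z/q\Z$ uniformly at random, and let $Z_{k,g}=|P_k\cap\chi^{-1}(g)|$. Two distinct vectors $u,v\in P_k$ satisfy $0<|u-v|\le2T<q$, so $u-v\notin q\Lambda$. Therefore $\chi(u)=\chi(v)$ with probability $1/q$, and
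\[
\E\sum_{g\in\Z/q\Z}\Big(Z_{k,g}-\frac{|P_k|}q\Big)^2
=|P_k|+\frac{|P_k|(|P_k|-1)}q-\frac{|P_k|^2}q\le|P_k|.
\]
For active $k$, the probability that $Z_{k,g}<|P_k|/(2q)$ for some $g$ is thus at most $4q^2/|P_k|\le4q^22^{-d}$. Since $4mq^22^{-d}<1$, by \eqref{eq:Pk} we can fix $\chi$ such that
\[
Z_{k,g}\ge2^{l_k}n_k\qquad\text{for all active }k\text{ and all }g\in\Z/q\Z.
\]
Assign the residues $1,\dots,K$ bijectively to the pairs $(k,i)$ with $1\le i\le l_k$, and denote them by $g_{k,i}$. Choose sets
\[
S_{k,i}\subseteq P_k\cap\chi^{-1}(g_{k,i}),\qquad|S_{k,i}|=2^in_k.
\]
By \eqref{eq:K} the $2K$ residues $\pm g_{k,i}$ are distinct. Hence the $2K$ sets $\pm S_{k,i}$ are pairwise disjoint.

\medskip
\textbf{3) The norm.}
Since $\Lambda$ is discrete, for each active $k$ we can choose numbers
\[
r_{k+1}<\tau_{k,1}<\dots<\tau_{k,l_k+1}<(1+\eta)r_{k+1}
\]
such that no vector of $\Lambda$ has length in $(r_{k+1},\tau_{k,l_k+1}]$. On the primitive vectors of length at most $T$, define
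\[
w(v)=\begin{cases}
\tau_{k,i},&\text{if }v\in S_{k,i}\cup(-S_{k,i}),\\
\tau_{k,l_k+1},&\text{for the remaining }v\in P_k\text{ with }k\text{ active},\\
|v|,&\text{otherwise.}
\end{cases}
\]
This function is even, and $|v|\le w(v)\le(1+\eta)^2|v|\le(1+3\eta)|v|$. As $3\eta\le\frac14d^{-4/5}$, Lemma \ref{prescribe} applies with $\varepsilon=3\eta$. Let $\|\cdot\|$ be the resulting norm.

Fix $(k,i)$ with $1\le i\le l_k$. The set $\{v\in\Lambda:\|v\|\le\tau_{k,i}\}$ contains $S_{k,i}$. Each of its elements satisfies $|v|\le\tau_{k,i}$, and hence $|v|\le r_{k+1}$. Such an element has length at most $r_k$, or is counted in \eqref{eq:nonprim}, or lies in $P_k$. In the last case $w(v)\le\tau_{k,i}$, so $v\in\pm S_{k,j}$ for some $j\le i$. Consequently
\[
|\{v\in\Lambda:\|v\|\le\tau_{k,i}\}|\le2n_k+2\sum_{j=1}^i2^jn_k\le4|S_{k,i}|.
\]
Finally, take a linear map $A$ with $A\Z^d=\Lambda$, and put
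\[
G=\{x\in\R^d:\|Ax\|\le1\},\qquad\mathcal E=\{x\in\R^d:|Ax|\le1\}.
\]
Then $G\subseteq\mathcal E\subseteq(1+3\eta)G$, and the homomorphism $\chi\circ A$ shows that $G$ is $(K,1/4)$-biased at the radii $\tau_{k,i}$.
\end{proof}

\section{Proof of Theorem \ref{classes}}

By Lemma \ref{test}, in each part it is enough to exhibit a suitably biased body.

\subsection{Permutation invariant bodies}
Write $s=s(x)=x_1+\dots+x_d$ and $\mathbf 1=(1,\dots,1)$. The map $x\mapsto x-\frac{s}{2d}\mathbf 1$ halves $\mathbf 1$ and fixes its orthogonal complement. So the set $G$ in part (1) is a symmetric convex body, and it is clearly permutation invariant.

For an integer $1\le n\le d/3$, let $\tau_n=\frac12+\frac n{2d}\le\frac23$. Suppose that $x\in B_{\tau_n}$ and $s\ge0$. Averaging the inequalities $x_i-\frac s{2d}\le\tau_n$ over $i$ gives $\frac s{2d}\le\tau_n$. Hence $-\tau_n\le x_i\le2\tau_n$ for all $i$, and $x\in\{0,1\}^d$. A non-zero $x\in\{0,1\}^d$ has $\|x\|_G=1-\frac s{2d}$, so it lies in $B_{\tau_n}$ exactly when $s\ge d-n$. The points with $s<0$ are obtained by reflection. Since $\binom d{i-1}\le\frac12\binom di$ for $1\le i\le d/3$, we get
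\[
N(\tau_n)=1+2\sum_{i=0}^n\binom di\le5\binom dn.
\]
Exactly $\binom dn$ of these points have $s=d-n$. Taking $\chi(x)=s(x)\bmod d$ shows that $G$ is $(\lfloor d/3\rfloor,1/5)$-biased. \qed

\subsection{Unconditional bodies in isotropic position}
Let $K=2^m$ be the largest power of $2$ with $48K\le d$. Then $m\ge1$ and $K>d/96$. Since $\sum_{j\ge0}(j+1)^22^{-j}=12$, we can partition $[d]$ into sets $I_0,\dots,I_{m-1}$ with
\[
|I_j|\ge4(j+1)^22^{m-j}.
\]
For integers $k\ge0$ put $n_j(k)=1+\lfloor k/2^j\rfloor$ and
\[
X_k=\big\{x\in\{-1,0,1\}^d:\ |\supp(x)\cap I_j|\le n_j(k)\text{ for all }j\big\}.
\]

\medskip
\textbf{1) The sets $X_k$ concentrate on distinct cosets.}
Let $0\le k<K$, so that $n_j(k)\le2^{m-j}$. Fix $j$, and write $b=|I_j|$ and $n=n_j(k)$. There are $c_i=2^i\binom bi$ vectors in $\{-1,0,1\}^{I_j}$ with exactly $i$ non-zero coordinates. For $1\le i\le n$ we have
\[
\frac{c_{i-1}}{c_i}=\frac i{2(b-i+1)}\le\frac nb\le\frac1{4(j+1)^2}.
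\]
The set $X_k$ is a product over the blocks $I_j$. Hence the proportion of $x\in X_k$ with $|\supp(x)\cap I_j|<n_j(k)$ is at most $1/(4(j+1)^2)$. These proportions add up to less than $1/2$. So the homomorphism
\[
\chi(x)=\Big(\sum_{i\in I_j}x_i\bmod2\Big)_{0\le j<m}
\]
takes the value $(n_j(k)\bmod2)_j$ on at least half of $X_k$. This value determines the binary digits of $k$, so the $K$ values are distinct.

\medskip
\textbf{2) The sets $X_k$ are balls of a single norm.}
For $A\subseteq[d]$, let $r(A)$ be the least $k\ge0$ such that $|A\cap I_j|\le n_j(k)$ for all $j$. The function $r$ is non-decreasing with respect to inclusion, and $r(A)=0$ when $|A|\le1$. For small $\varepsilon>0$, let $H$ be the unit ball of the 1-unconditional norm
\[
\|x\|_H=\max_{\emptyset\ne A\subseteq[d]}\frac{1+\varepsilon r(A)}{|A|}\sum_{i\in A}|x_i|.
\]
Singletons show that $H\subseteq[-1,1]^d$. Let $0\ne x\in\{-1,0,1\}^d$. A set $A\not\subseteq\supp(x)$ contributes at most $(1+\varepsilon r([d]))(1-1/d)\le1$ to the maximum. Therefore
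\begin{equation}\label{eq:H}
\|x\|_H=1+\varepsilon r(\supp(x)).
\end{equation}
All other non-zero lattice points have norm at least $2$.

\medskip
\textbf{3) Isotropic position.}
If $x\in[-1,1]^d\setminus H$, then the average of $|x_i|$ over some set $A$ with $|A|\ge2$ exceeds $1-\varepsilon$. So at least two coordinates of $x$ exceed $1-d\varepsilon$ in absolute value. It follows that $\Vol_d([-1,1]^d\setminus H)=O_d(\varepsilon^2)$. The covariance matrix of $H$ is therefore diagonal with entries $\frac13+O_d(\varepsilon^2)$.

Hence there is a diagonal matrix $D=I+O_d(\varepsilon^2)$ such that $G=DH$ is in isotropic position. This body is 1-unconditional, it tends to the cube as $\varepsilon\to0$, and $\|x\|_G=(1+O_d(\varepsilon^2))\|x\|_H$. By \eqref{eq:H}, for sufficiently small $\varepsilon$ we have
\[
\big(1+\varepsilon(k+\tfrac12)\big)G\cap\Z^d=X_k\qquad\text{for }0\le k<K.
\]
Thus $G$ is $(K,1/2)$-biased. \qed

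\subsection{Ellipsoids}
We take an orthogonal sum of lattices of different ranks, scaled so that each of them in turn supplies a fixed proportion of the points of the ball. Let $K=\lfloor(d/96)^{1/3}\rfloor$, and put $r_i=2^{i/(8K)}$ for $i\in\Z$.

For $j\in[K]$, let $\Lambda_j$ be a random lattice in $\R^{96Kj}$ as in Fact \ref{rogers}. Let $Y_{j,i}$ be the number of its primitive vectors of length at most $r_i$. We choose the covolume so that $\E Y_{j,0}=2^{-6j^2}$. Then
\[
\E Y_{j,i}=2^{12ij-6j^2}=2^{6i^2-6(i-j)^2}.
\]
Consider the three conditions
\begin{enumerate}
\item[(a)] $Y_{j,-3K}=0$;
\item[(b)] $\frac12\,2^{6j^2}\le Y_{j,j}\le\frac32\,2^{6j^2}$;
\item[(c)] $Y_{j,i}\le8^{-|i-j|}2^{6i^2}$ for all $i\in[K]\setminus\{j\}$.
\end{enumerate}
By Markov's inequality, (a) fails with probability at most $2^{-42}$, and (c) fails with probability at most $2\sum_{l\ge1}8^{-l}=2/7$. By Chebyshev's inequality, (b) fails with probability at most $8\cdot2^{-6j^2}\le1/8$. So for each $j$ we can fix a lattice $\Lambda_j$ satisfying all three conditions.

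The ranks add up to $48K^2(K+1)\le d$. Let $\Lambda\subseteq\R^d$ be the orthogonal sum of $\Lambda_1,\dots,\Lambda_K$ and of as many copies of $2\Z$ as are needed. By (a), all non-zero vectors of each $\Lambda_j$ are longer than $2^{-3/8}=r_K/\sqrt2$. Hence every non-zero vector of $\Lambda$ of length at most $r_K$ is a primitive vector of a single $\Lambda_j$. For $i\in[K]$, conditions (b) and (c) give
\[
|\{v\in\Lambda:|v|\le r_i\}|=1+\sum_{j=1}^KY_{j,i}\le1+\Big(\frac32+\frac27\Big)2^{6i^2}\le2\cdot2^{6i^2}.
\]

A random homomorphism $\Lambda_j\to\Z/2\Z$ maps a given primitive vector to $1$ with probability $1/2$. So some homomorphism $\chi_j$ equals $1$ on at least $\frac14\,2^{6j^2}$ vectors of $\Lambda_j$ of length at most $r_j$. Applying $\chi_j$ to the $j$-th component defines $\chi:\Lambda\to(\Z/2\Z)^K$. It maps at least one eighth of $\{v\in\Lambda:|v|\le r_j\}$ to the $j$-th basis vector. If $A\Z^d=\Lambda$, then the ellipsoid $\{x:|Ax|\le1\}$ is $(K,1/8)$-biased. \qed

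\section{Dyadic maximal function}

\begin{proof}[Proof of Theorem \ref{dyadic}]
We treat the two inequalities in turn.

\medskip
\textbf{1) Upper bound.}
Fix $G\in\K_d$ and put $h=\sqrt{d\log d}$. By Lemma \ref{interp} it suffices to show that $W_1^{\dy}(G)\lesssim h$. Note that $2^j=t_{jd}$. Call $j\in\Z$ \textit{good} if $a_{jd}\le h+3$. By Theorem \ref{growth}, at most $18h$ integers are not good. Each average is a contraction on $\ell^1(\Z^d)$, so together they contribute at most $18h$ to the weak type constant.

Let
\[
m=\lceil d\,2^{h+3}\rceil,\qquad L=\lceil\log(2d(d+m))\rceil\lesssim h.
\]
Suppose that $j$ is good and $i\le j-L$. By \eqref{eq:grid} we have $2^j+(d+m)2^i\le t_{jd+1}$. Lemma \ref{sumset} then gives
\[
|B_{2^j}+B_{2^i}|\le N(2^j)+\frac dm\,2^{h+3}N(2^j)\le2N(2^j).
\]
So Lemma \ref{tempered} applies, with $A=2$, to the good integers in any one residue class modulo $L$. Adding the sizes of the level sets, we obtain $W_1^{\dy}(G)\le18h+6L\lesssim h$.

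\medskip
\textbf{2) Lower bound.}
Since $W_p^{\dy}(G)\ge1$ for every $G$, we may assume that $d\ge3$. Let $K$ be the largest integer with $1+K(K+1)\le d$. Denote the coordinates by $s$, by $x_{i,l}$ with $i\in[K]$ and $l\in[K+1]$, and by $z_b$ for any that remain. Let $G$ be the parallelepiped defined by
\[
|s|\le1,\qquad|2^{i+1}x_{i,l}-s|\le1,\qquad|z_b|\le2^{-K-1}.
\]
Fix $j\in[K]$. All points of $B_{2^j}$ have $z_b=0$. For an integer $s$ with $|s|\le2^j$, the number of points of $B_{2^j}$ with first coordinate $s$ equals
\[
\omega(s)=\prod_{i=1}^K\nu_i(s)^{K+1},\qquad\text{where}\quad\nu_i(s)=\big|2^{i+1}\Z\cap[s-2^j,s+2^j]\big|.
\]
Among closed intervals of a given length, one with an endpoint at $0$ contains the largest number of multiples of $2^{i+1}$. Hence $\nu_i(s)\le\nu_i(2^j)=\nu_i(-2^j)$ for all $i$. Moreover $\nu_j(2^j)=2$, while $\nu_j(s)=1$ for $|s|<2^j$. Therefore
\[
\sum_{|s|<2^j}\omega(s)\le2^{j+1}2^{-K-1}\omega(2^j)\le\omega(2^j),
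\]
and $N(2^j)\le3\omega(2^j)$. Taking $\chi=s\bmod2^{K+1}$ shows that $G$ is $(K,1/3)$-biased at the radii $2,4,\dots,2^K$. Since $K\approx\sqrt d$, Lemma \ref{test} completes the proof.
\end{proof}

\section{Full maximal function}

\begin{proof}[Proof of Theorem \ref{main}]
For large $d$, Proposition \ref{extremal} and Lemma \ref{test} give a body, as close to an ellipsoid as required, with
\[
C_p(G)\ge W_p(G)\ge\frac14\Big(\frac{d\log d}{20}\Big)^{1/p}\qquad\text{for all }p\in[1,\infty).
\]
In the finitely many remaining dimensions any ellipsoid will do, since $W_p(G)\ge1$. This proves the lower bounds.

By Lemma \ref{interp}, it remains to show that $W_1(G)\lesssim d\log d$ for every $G\in\K_d$. Let $0\le f\in\ell^1(\Z^d)$, and put
\[
\mathcal S_nf=\sup_{t_n\le t\le t_{n+1}}\M_t^Gf,
\]
so that $\M_*^Gf=\sup_{n\in\Z}\mathcal S_nf$. Call $n$ \textit{regular} if $a_n\le4$ and $a_{n+1}\le4$, and let $J$ be the set of all other integers. By Theorem \ref{growth}, at most $18d\log d$ integers satisfy $a_n>4$. Hence $|J|\le36d\log d$.

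\medskip
\textbf{1) The integers $n\in J$.}
The sets $B_t$ with $t\in[t_n,t_{n+1}]$ form a finite nested family. Group them according to the value of $\lfloor\log(N(t)/N(t_n))\rfloor$. There are at most $1+a_n$ groups. Within a group, every average of $f$ is at most twice the average over the largest set. So $\|\mathcal S_nf\|_{\ell^1}\le2(1+a_n)\|f\|_{\ell^1}$. Using Theorem \ref{growth} once more, we get
\begin{equation}\label{eq:irregular}
\Big\|\sup_{n\in J}\mathcal S_nf\Big\|_{\ell^1}
\le2\Big(4|J|+\sum_{n\in\Z}(a_n-3)_+\Big)\|f\|_{\ell^1}
\lesssim d\log d\,\|f\|_{\ell^1}.
\end{equation}

\medskip
\textbf{2) The regular integers.}
If $n$ is regular, then $\mathcal S_nf\le16\M^G_{t_{n+1}}f$, because $a_n\le4$. Let $L=\lceil d\log(2d)\rceil$. For $n'\le n-L$ we have $t_{n'+1}\le t_{n+1}/(2d)$. By \eqref{eq:grid} and the inequality $a_{n+1}\le4$,
\[
|B_{t_{n+1}}+B_{t_{n'+1}}|\le N(t_{n+2})\le16N(t_{n+1}).
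\]
So Lemma \ref{tempered} applies, with $A=16$, to the sets $B_{t_{n+1}}$ as $n$ runs over the regular integers in one residue class modulo $L$. Summing over the $L$ classes gives, for every $\lambda>0$,
\begin{equation}\label{eq:regular}
\lambda\Big|\Big\{\sup_{n\notin J}\mathcal S_nf>\lambda\Big\}\Big|\le16\cdot34\,L\,\|f\|_{\ell^1}\lesssim d\log d\,\|f\|_{\ell^1}.
\end{equation}
Together, \eqref{eq:irregular} and \eqref{eq:regular} show that $W_1(G)\lesssim d\log d$.
\end{proof}

\end{document}
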